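\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{nb}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Arbitrary hyperk\"ahler metrics and wall-crossing]
{Arbitrary hyperk\"ahler metrics on elliptic surfaces, holomorphic discs and wall-crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chan identified the jumps of the twistor coordinates of the Ooguri-Vafa metric with the wall-crossing formulas given by holomorphic discs. We extend this to every hyperk\"ahler metric on an elliptic fibration with nodal fibers, without assuming symmetry, completeness or collapsing. The formulas hold up to an exponential error whose rate is the distance to the boundary of the base, and this rate is optimal. For every Ricci-flat K\"ahler metric on every elliptic K3 surface, the jumps are given to all exponential orders by open Gromov-Witten invariants.
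\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This note asks how much of the relation between the Ooguri-Vafa metric and holomorphic discs, found by Chan \cite{Chan}, depends on that particular metric.

Gaiotto, Moore and Neitzke \cite{GMN} describe the Ooguri-Vafa metric by holomorphic Darboux coordinates $\chi_e(\zeta),\chi_m(\zeta)$ on the fibers of its twistor space. When the twistor parameter $\zeta$ crosses one of two rays, $\chi_m$ is multiplied by $(1+\chi_e^{\pm1})^{\mp1}$. The main result of \cite{Chan} is that these jumps are equivalent to the disc corrections in Auroux's construction \cite{Auroux} of the SYZ mirror. Both sides are computed from explicit formulas which rely on a circle symmetry.

The symplectic form and the Lagrangian fibration from which the mirror is built involve only the holomorphic two-form of the elliptic surface. They do not change when the K\"ahler form is changed. We prove that the jumps do not change either. We first show that every hyperk\"ahler metric on an elliptic fibration $X\to B$ has Darboux coordinates of Gaiotto-Moore-Neitzke type near each smooth fiber, for small $\zeta$ in sectors. Our main results, Theorems~\ref{main} and~\ref{K3}, are then as follows.

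\medskip
\noindent\textit{If the singular fibers are nodal, then for any hyperk\"ahler metric the jumps over $b\in B$ are given by any wall-crossing structure which agrees with Chan's formulas at the nodes. The error is $O(e^{-E/|\zeta|})$ for every $E$ less than the distance from $b$ to the boundary of $B$.}

\medskip
\noindent\textit{On an elliptic K3 surface with arbitrary singular fibers, and in any K\"ahler class, the jumps of the Ricci-flat metric at a generic fiber are the wall-crossing transformations given by holomorphic discs, to every exponential order.}

\medskip
The range of $E$ in the first statement cannot be enlarged, even for the fibration studied in \cite{Chan} (Proposition~\ref{sharp}). The jumps are also invariants of the metric (Proposition~\ref{unique}). Thus the disc generating functions can be read off from the germ of the hyperk\"ahler structure along one fiber.

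Let us place this among earlier work. Lu \cite{Lu} pursued Chan's comparison for Hitchin systems. Tulli \cite{Tulli19} interpreted the Ooguri-Vafa coordinates as Stokes data, and Fredrickson and Zimet \cite{FZ} constructed Ooguri-Vafa-like metrics in all dimensions from their jumps. On the symplectic side, Lin \cite{Lin17,Lin21,Lin20} defined the disc counts of elliptic K3 surfaces and proved the Kontsevich-Soibelman formula \cite{KS08} for them. We use his results in Section~\ref{secK3}. Gross and Wilson \cite{GW} approximated K3 metrics by the Ooguri-Vafa metric when the fibers are small. That such counts should govern the twistor space is part of the picture proposed in \cite{GMN}, \cite{KS13} and, for K3 surfaces, \cite{KTZ}. What is new here is that the metric is given in advance and is arbitrary. We need neither a formula for it nor an approximation to it.

Several ideas are borrowed. Sectorial normal forms near an elliptic curve appear in the work of Loray, Touzet and Voronin \cite{LTV}. The link between wall-crossing and Borel transforms is developed in \cite{KS20}, and formal twistor coordinates for Joyce structures are studied in \cite{Tulli26}. Our nodal model is a form of the Gamma function solution in \cite{Bridgeland}. The descent in the proof of Theorem~\ref{main} is an analytic version of the attractor flow used in \cite{KS13,Lin17}.

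Section~\ref{sec2} constructs the coordinates. In Section~\ref{sec3} we compute their jumps near a nodal fiber, and then propagate the answer over the base by a minimum principle. Section~\ref{secK3} treats K3 surfaces.

\section{Darboux coordinates for an arbitrary hyperk\"ahler metric}\label{sec2}

Let $\psi:X\to B$ be a proper elliptic fibration over a connected Riemann surface, smooth over $B'\subset B$. Write $X_U=\psi^{-1}(U)$ and $X_b=\psi^{-1}(b)$, and let $F$ be the fiber class. A hyperk\"ahler metric is given by a K\"ahler form $\omega_3$ and a holomorphic two-form $\omega_+$ with $\omega_+\wedge\bar\omega_+=2\omega_3^2$. We rescale both so that $\int_F\omega_3=\pi$. The twistor space \cite{HKLR} carries the fiberwise holomorphic forms
$$\Omega(\zeta)=2\pi i\,(\zeta^{-1}\omega_++2i\omega_3+\zeta\bar\omega_+),$$
which are those of \cite{Chan} with $\epsilon=\pi$. We only use the following properties.

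\begin{defn}
An admissible family is a complex structure on $\cX=X\times D$, where $D$ is a disc with coordinate $\zeta$, together with a relative holomorphic symplectic form $\varpi$. We require that $\zeta$ and the sections $\{p\}\times D$ are holomorphic, that the central fiber is $(X,\omega_+)$, and that $\int_F\varpi=2\pi i\zeta$. We put $\Omega=2\pi i\,\varpi/\zeta$.
\end{defn}

The central charge of $\gamma\in H_2(X,X_b;\Z)$ is $Z_\gamma(b)=\int_\gamma\omega_+$. For $\mu\in H_1(X_b,\Z)$, define a holomorphic one-form near $b\in B'$ by $dZ_\mu(v)=\oint_\mu\iota_v\omega_+$, so that $dZ_\gamma=dZ_{\partial\gamma}$. We write $\langle\,,\rangle$ for the intersection form of the fiber, and apply it to relative classes through $\partial$. Locally we fix a basis with $\langle\mu_1,\mu_2\rangle=1$ and primitives $Z=(Z_1,Z_2)$ of $dZ_{\mu_1},dZ_{\mu_2}$. Then $\im(dZ_2/dZ_1)>0$.

We begin with two model families. Put $h=2\pi i\zeta$. Near a smooth fiber, take $a=Z_1$ as coordinate on a small disc $U$. Then $X_U$ is the quotient of $U\times\C/2\pi i\Z$ by $z\mapsto z+2\pi iZ_2'(a)$, and $\omega_+=\frac1{2\pi i}da\wedge dz$. We deform the identification to
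\begin{equation}\label{Tsm}
T(a,z)=\Big(a-h,\ z+\frac{Z_2(a)-Z_2(a-h)}{\zeta}\Big).
\end{equation}
Near a nodal (type $I_1$) fiber, take $a=Z_{\gamma_e}$, where $\gamma_e$ is the Lefschetz thimble. In the Tate uniformization, $X_U$ is glued from a domain in $\C^2$ with $a=xy$ and $\omega_+=\frac1{2\pi i}dy\wedge dx$. The gluing is $x\mapsto a\,e^{2\pi iP'(a)}x$ for some $P\in\cO(U)$, and $Z_2=\frac1{2\pi i}(a\log a-a)+P(a)$. We deform the gluing to
\begin{equation}\label{Tnod}
T(a,x)=\big(a-h,\ (a-h)\,e^{(P(a)-P(a-h))/\zeta}\,x\big).
\end{equation}
In the coordinates $x,y$ this is a local biholomorphism from $\{x\ne0\}$ to $\{y\ne0\}$. In both cases $T$ is symplectic and holomorphic at $\zeta=0$. Gluing a neighborhood of a fundamental domain by $T$ gives a germ of a family $\cY$ with central fiber $X_U$. By Stokes' theorem its period on $F$ is $h$.

\begin{prop}\label{formal}
Near a smooth or nodal fiber there is an isomorphism $\hat\Phi$ from $\cX$ to $\cY$, formal in $\zeta$, which preserves $\zeta$ and $\varpi$ and is a translation along the fibers at $\zeta=0$.
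\end{prop}
\begin{proof}
Let $\mathcal V$ be the sheaf of holomorphic symplectic vector fields on $X_U$. Hamiltonians give an exact sequence $0\to\C\to\cO\to\mathcal V\to0$. On a cover by Darboux polydiscs, the two formal families are described by cocycles $g,g'$ of formal symplectomorphisms.

Suppose that $g\equiv g'$ modulo $\zeta^k$, with $k\ge1$. Their difference defines a class $\eta\in H^1(X_U,\mathcal V)$. If $\eta=0$, a change of trivializations of order $\zeta^k$ makes them agree modulo $\zeta^{k+1}$. The image of $\eta$ in $H^2(X_U,\C)$ is, up to sign, the coefficient of $\zeta^k$ in the difference of the classes of the symplectic forms (this is the differential of the period map; see \cite{KV}). It vanishes, because $F$ generates $H_2(X_U)$. So $\eta$ comes from $H^1(X_U,\cO)=H^0(U,R^1\psi_*\cO)$.

Let $\kappa\in H^1(X_U,\mathcal V)$ be the Kodaira-Spencer class of $g$. Applying it to $G\in\cO(U)$ gives $\kappa(G)=G'\,\kappa(a)\in H^1(X_U,\cO)$. Under $\omega_+$, the class $\kappa$ corresponds to the $(1,1)$-part of $\partial_\zeta\varpi(0)$. Hence the Serre pairing of $\kappa(a)$ with the relative one-form $\omega_+/da$ is a fixed nonzero multiple of $\int_F\partial_\zeta\varpi(0)=2\pi i$. This holds on smooth fibers, and so on all of $U$. Therefore $\kappa(a)$ generates the line bundle $R^1\psi_*\cO$, and $G\mapsto\kappa(G)$ is surjective.

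Conjugate $g$ by $\exp(\zeta^{k-1}v_G)$, where $v_G$ is the Hamiltonian field of $G$. This leaves $g$ unchanged modulo $\zeta^k$. For $k\ge2$ it changes $\eta$ by $\pm[v_G,\kappa]$, which is the image of $\pm\kappa(G)$. For $k=1$ the change is the image of $\pm\int_0^1\exp(sv_G)^*\kappa(G)\,ds$. This is again $\pm\kappa(G)$, since translations act trivially on $R^1\psi_*\cO$. So we can arrange $\eta=0$, and the result follows by induction.
\end{proof}

Let $b\in B'$ and let $l$ be a ray in the $\zeta$-plane. We work on sets $X_U\times S$, where $U\ni b$ is a small disc and $S$ is a small open sector around $l$ with vertex $0$. Both are shrunk as needed. A function has \textit{order greater than $E$} at $(b,l)$ if it is $O(e^{-E'/|\zeta|})$ on such a set for some $E'>E$. We write $f\equiv_Eg$ when $f-g$ has this property. \textit{Exponentially small} means of order greater than $0$, and \textit{flat} means $O(|\zeta|^m)$ for all $m$.

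\begin{defn}
A Darboux chart at $(b,l)$ is a holomorphic map $w=(w_1,w_2):X_U\times S\to(\C/2\pi i\Z)^2$ such that
\begin{enumerate}
\item[(a)] $\oint_\nu dw_i=2\pi i\langle\nu,\mu_i\rangle$ for $\nu\in H_1(X_b,\Z)$, and $\re(w-Z/\zeta)$ is bounded;
\item[(b)] $dw_1\wedge dw_2=\Omega(\zeta)$ for each $\zeta$.
\end{enumerate}
\end{defn}

We call a smooth map $\lambda$ satisfying (a) \textit{tube coordinates} if three further conditions hold. The first derivatives of $\lambda-Z/\zeta$ along $X$ are bounded. The map $(\lambda,\zeta)$ is a diffeomorphism onto a set containing a tube
$$\{(\lambda,\zeta):\ \zeta\in S,\ |\re(\lambda_i-Z_i(b)/\zeta)|<\rho/|\zeta|\}.$$
Finally, all derivatives of this map and of its inverse grow at most polynomially in $1/|\zeta|$. Since $\re(Z/\zeta)$ is a coordinate system on $U$, shrinking the tube is equivalent to shrinking $X_U\times S$.

A holomorphic function on a tube has a Laurent expansion $H=\sum_{n\in\Z^2}H_n(\zeta)e^{n\cdot w}$, and for each $\zeta$
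\begin{equation}\label{laurent}
|H_n(\zeta)\,e^{n\cdot Z(b)/\zeta}|\le e^{-\rho(|n_1|+|n_2|)/|\zeta|}\sup|H(\cdot,\zeta)|.
\end{equation}

The model (\ref{Tsm}) has the Darboux chart
$$w^0=(a/\zeta,\ z+Z_2(a)/\zeta),$$
and these are tube coordinates. Indeed, the fibers of $w^0$ are the orbits of $T$, and $\re z$ decreases by about $2\pi\im Z_2'(b)$ at each step of an orbit. Take $Z(b)=0$. A point of the tube has a preimage with $a=O(\rho)$ and $\re z=O(\rho/|\zeta|)$. This preimage reaches the fundamental domain in $O(\rho/|\zeta|)$ steps, during which $a$ stays $O(\rho)$. The bounds on derivatives are clear from the formula.

\begin{lem}\label{dbar}
Let $\lambda$ be tube coordinates and let $E\ge0$. Suppose that $\bar\partial\lambda$ and $d\lambda_1\wedge d\lambda_2-\Omega$, with all their derivatives, are $O(|\zeta|^me^{-E/|\zeta|})$ for every $m$. Then for every $m$ there are tube coordinates $w$ which form a Darboux chart, such that $w-\lambda$ and its first derivatives are $O(|\zeta|^me^{-E/(2|\zeta|)})$.
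\end{lem}
\begin{proof}
Take $Z(b)=0$, and let $\tau=e^{i\vartheta}/\zeta$ be positive on $l$. In the coordinates $(\lambda,\tau)$, the complex structure of $\cX$ differs from the standard one by a tensor which is flat with all its derivatives. Put
$$r=\big(R^2+|\re\lambda|^2+(\im\tau)^2\big)^{1/2}-\rho\re\tau,\qquad W=\{r<0\}.$$
For small $\rho$ and large $R$, the closure of $W$ lies in the coordinate domain, and $W$ contains the unit neighborhood of a smaller tube. The first and second derivatives of $r$ are bounded, and its standard Levi form on $W$ is at least $\frac14|\tau|^{-3}$. For large $R$, its Levi form on $\cX$ is therefore at least $\frac18|\tau|^{-3}$. So $W$ is Stein, with exhaustion $|\tau|^2-1/r$. The weight
$$\varphi=-\log(1-r)-2m\log|\tau|-2E\re\tau$$
has Levi form between $c|\tau|^{-4}$ and $C$.

On a Stein threefold, a $\bar\partial$-closed $(3,1)$-form $f$ equals $\bar\partial u$ with $\int|u|^2e^{-\varphi}\le\int|f|^2e^{-\varphi}$, whenever the right side is finite. Here norms are taken in the metric $i\partial\bar\partial\varphi$ \cite[VIII.6.1]{Demailly}. Apply this to $\bar\partial\lambda_i\wedge\Omega\wedge d\tau$. The right side is finite by hypothesis, and $\Omega\wedge d\tau$ is comparable to the standard holomorphic volume form. We obtain functions $u_i$ with $\bar\partial u_i=\bar\partial\lambda_i$ and $\tau^me^{E\tau}u_i\in L^2(W)$. By elliptic estimates on unit balls, $u_i$ and its derivatives are $O(|\tau|^{-m}e^{-E\re\tau})$ on the smaller tube. Thus $w=\lambda-u$ are holomorphic tube coordinates.

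Now $\Omega=(1+f)\,dw_1\wedge dw_2$, where $f$ is holomorphic and satisfies the same bound. Its constant Laurent coefficient vanishes, because both two-forms have integral $(2\pi i)^2$ on $F$. Integrating term by term gives $f\,dw_1\wedge dw_2=d\alpha$, with the same bound for $\alpha$ on a smaller tube. Moser's argument then corrects $w$, by a term of this size, so that (b) holds. As $m$ is arbitrary and $\re\tau\ge|\tau|/2$, the lemma follows.
\end{proof}

\begin{prop}\label{charts}
Darboux charts exist at every $(b,l)$, and they are tube coordinates. Any two differ by a function of $\zeta$ plus an exponentially small term.
\end{prop}
\begin{proof}
By Borel's lemma, $\hat\Phi$ is the Taylor series along $\zeta=0$ of a smooth map $\Phi$ preserving $\zeta$. Then $\bar\partial\Phi$ and $\Phi^*\varpi-\varpi$ are flat. Lemma~\ref{dbar}, applied to $w^0\circ\Phi$ with $E=0$, gives a chart $w$. If $w'$ is another chart, then $e^{\pm(w_i'-w_i)}$ are bounded holomorphic functions on a tube. By (\ref{laurent}) they are exponentially close to their constant terms on a smaller tube.
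\end{proof}

The function of $\zeta$ can be fixed by periods. Let $\mu=n_1\mu_1+n_2\mu_2$. In a given chart, let $O_p$ be the loop $s\mapsto w(p)+2\pi is(-n_2,n_1)$, $0\le s\le1$, which has class $\mu$. Put $\sigma(\mu)=1$ if $\mu$ is divisible by $2$, and $\sigma(\mu)=-1$ otherwise. For a relative class $\gamma$ with $\partial\gamma=\mu$, define
$$\chi_\gamma(p)=\sigma(\mu)\exp\Big(\frac1{2\pi i}\int_C\Omega\Big),$$
where $C$ is a chain of class $\gamma$ with boundary $O_p$. For a one-cycle $c\subset X_U$ of class $\mu$, define $\chi_c$ by the same formula, with $C\subset X_U$ and $\partial C=O_p-c$. The choice of $C$ does not matter, because $\int_F\Omega=(2\pi i)^2$.

By Stokes' theorem, each of these functions is $e^{n\cdot w}$ times a function of $\zeta$. They are multiplicative in $\gamma$ and $c$. Indeed, the triangle spanned by the loops of classes $\mu,\mu'$ contributes $(-1)^{\langle\mu,\mu'\rangle}$, which equals $\sigma(\mu)\sigma(\mu')\sigma(\mu+\mu')$. For loops $c_i\subset X_b$ of class $\mu_i$, Stokes' theorem gives
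\begin{equation}\label{norm}
\begin{aligned}
\log\chi_{c_1}&=w_1+\pi i-\frac1{2\pi i}\oint_{c_1}w_1\,dw_2,\\
\log\chi_{c_2}&=w_2+\pi i+\frac1{2\pi i}\oint_{c_2}w_2\,dw_1.
\end{aligned}
\end{equation}
So $(\log\chi_{c_1},\log\chi_{c_2})$ is again a Darboux chart, with $Z(b)=0$. We call it \textit{normalized}. In a normalized chart,
\begin{equation}\label{chi}
\chi_\gamma=c_\gamma(\zeta)\,e^{Z_\gamma(b)/\zeta}\,e^{n\cdot w},\qquad
\{\chi_\gamma,\chi_{\gamma'}\}=\langle\gamma,\gamma'\rangle\chi_{\gamma+\gamma'},
\end{equation}
where $\{f,g\}=df\wedge dg/\Omega$. The factor $c_\gamma$ is holomorphic and nonzero at $\zeta=0$, and does not depend on the chart.

We record three consequences. First, by (\ref{norm}) and Proposition~\ref{charts}, \textit{two normalized charts differ by an exponentially small term}. Second, the flow of an exponentially small Hamiltonian $H$ takes normalized charts to normalized charts, because the derivatives of the integrals in (\ref{norm}) along the flow are $\pm\oint dH=0$. Third, changing the basis or the loops, or moving the loops to a nearby fiber, changes all normalized charts by one and the same affine map. So these choices play no role below.

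\section{Wall-crossing and the jumps of the Darboux coordinates}\label{sec3}

The \textit{mass} of $\gamma$ at $b$ is $|Z_\gamma(b)|$, and its \textit{BPS ray} is $l_\gamma(b)=\{\zeta:Z_\gamma(b)/\zeta<0\}$. For $|\zeta|=1$, a disc of class $\gamma$ and area $A$ which is holomorphic in the twistor fiber over $\zeta$ has $Z_\gamma=-i\zeta A$. So the walls of the SYZ construction occur where a BPS ray passes through $-i\zeta$. This is the dictionary of \cite{Chan}, and we use it to write disc corrections as transformations attached to rays.

Given numbers $N(\gamma;b)$, for $b\in B'$ and $\partial\gamma\neq0$, let $K_l(b)$ be the formal time-one flow of the Hamiltonian
\begin{equation}\label{ham}
\sum_{l_\gamma(b)=l}N(\gamma;b)\,\chi_\gamma,
\end{equation}
with the convention $\dot f=\{f,H\}$. The following is the notion of \cite{KS08,KS13} in the form we need.

\begin{defn}
The numbers $N$ form a wall-crossing structure if, for every $b_0\in B'$ and $E>0$, there is a finite set $\Sigma$ of classes, with masses in $(0,E]$ at $b_0$, such that the following hold for $b$ near $b_0$.
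\begin{enumerate}
\item[(W1)] Every class with $N(\gamma;b)\ne0$ and $|Z_\gamma(b)|\le E$ lies in $\Sigma$.
\item[(W2)] Consider the classes of $\Sigma$ whose ray at $b_0$ is $l$, and let $l^1,\dots,l^m$ be their rays at $b$ in counter-clockwise order. Keeping only classes of $\Sigma$ in (\ref{ham}), we have $K_l(b_0)=K_{l^m}(b)\circ\dots\circ K_{l^1}(b)$ modulo terms of mass greater than $E$ at $b_0$.
\end{enumerate}
We say that $N$ has Ooguri-Vafa initial data if also
\begin{enumerate}
\item[(W3)] for each nodal fiber there is $c>0$ such that, near this fiber and among classes of mass less than $c$, we have $N(k\gamma_e;b)=(-1)^{k-1}/k^2$ for $k\ne0$, and $N=0$ otherwise.
\end{enumerate}
\end{defn}

Let the superscripts $+$ and $-$ denote the counter-clockwise and the clockwise side of a ray. Put $\chi_e=\chi_{\gamma_e}$ and $\chi_m=e^{w_2}$, where $\mu_1=\partial\gamma_e$. The flows in (W3) fix $\chi_e$ and give
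\begin{equation}\label{OV}
\chi_m^-=\chi_m^+(1+\chi_e)\ \text{ on }l_{\gamma_e},\qquad
\chi_m^+=\chi_m^-(1+\chi_e^{-1})\ \text{ on }l_{-\gamma_e}.
\end{equation}
These are the wall-crossing formulas of \cite{Chan}.

\begin{defn}
Let $(K_l)$ be transformations indexed by rays, all but finitely many of them trivial. A system of charts at $b$ with jumps $(K_l)$ to order $E$ consists of finitely many rays, including those with $K_l\neq\mathrm{id}$, and a normalized chart near each closed sector between consecutive rays, such that
$$w^+\equiv_EK_l(w^-)\quad\text{at }(b,l)$$
for each of these rays. The family $\cX$ realizes $N$ to order $E$ at $b$ if such a system exists when $K_l$ is the flow of the part of (\ref{ham}) of mass at most $E$.
\end{defn}

Terms of mass greater than $E$ have order greater than $E$ on their own rays, so finitely many of them can be added or dropped freely. Fix $\cX$ and a wall-crossing structure $N$. Let $\cE(b)$ be the supremum of the orders to which $N$ is realized at $b$. By Section~\ref{sec2} we have $\cE(b)>0$.

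\begin{lem}\label{move}
Let $K_l$ be the flows of (\ref{ham}) at $b_0$, truncated at mass $E_1$. For $b$ near $b_0$ and $E\le E_1$, the structure $N$ is realized to order $E$ at $b$ if and only if there is a system at $b$ with jumps $(K_l)$ to order $E$. In particular, $\cE$ is lower semicontinuous.
\end{lem}
\begin{proof}
Take $\Sigma$ for $E_1$, and thin disjoint sectors $V_l$ around its rays at $b_0$. If $U$ and $V_l$ are small, each $\chi_\gamma$ with $\gamma\in\Sigma$ and $l_\gamma(b_0)=l$ decays on $X_U\times V_l$ at a rate as close as we like to its mass at $b_0$. The sums of these masses form a discrete set. So the flows in (W2) are defined on $X_U\times V_l$, and (W2) holds there with an error $O(e^{-E'/|\zeta|})$ for some $E'>E_1$.

A jump $K$ can be moved within $V_l$ by composing the charts it passes over with $K^{\pm1}$. This keeps the charts normalized and respects $\equiv_E$. Moving the jumps on $l^1,\dots,l^m$ to $l$, in order, or moving them back, proves the equivalence. The last statement follows because a system at $b_0$ is also a system, to the same order, at nearby points.
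\end{proof}

\begin{prop}\label{node}
If $N$ has Ooguri-Vafa initial data, then $\cE$ is bounded below by a positive constant near each nodal fiber.
\end{prop}
\begin{proof}
We first compute in the model (\ref{Tnod}). Put $s=a/h$ and
$$\Lambda(s)=\frac{\Gamma(s)}{\sqrt{2\pi}\,s^{s-1/2}e^{-s}},\qquad|\arg s|<\pi.$$
Near a fiber with $a\neq0$, set
$$\chi_e=-e^{a/\zeta},\qquad
\chi_m^R=x\,a^{-1/2}e^{Z_2/\zeta}\Lambda(s),\qquad
\chi_m^L=x\,a^{-1/2}e^{Z_2/\zeta}\Lambda(-s)^{-1}.$$
We use $R$ near the half-plane $\re s\ge0$, and $L$ near $\re s\le0$. Up to constants, the last two functions are $xe^{P/\zeta}h^{s-1/2}\Gamma(s)$ and $xe^{P/\zeta}(-h)^{s-1/2}/\Gamma(1-s)$, so all three are $T$-invariant. By Stirling's formula, $\Lambda(s)$ and $\Lambda(-s)^{-1}$ have the same asymptotic series $1+O(\zeta)$. The pairs $w^R,w^L$ given by $(\log\chi_e,\log\chi_m)$ are therefore Darboux charts and tube coordinates. In fact they become $w^0+(\pi i,0)$ on setting $e^z=xa^{-1/2}\Lambda(\pm s)^{\pm1}$. The reflection formula gives
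$$\chi_m^R/\chi_m^L=\Lambda(s)\Lambda(-s)=(1+\chi_e^{\pm1})^{-1}\quad\text{for }\pm\im s>0,$$
which is exactly (\ref{OV}). Also $\Omega=\zeta^{-1}d(y\,dx)$, so the definition of $\chi_{\gamma_e}$ gives $\chi_{\gamma_e}=\chi_e$.

Next we control the divergence of $\hat\Phi$. A formal series $\sum f_k\zeta^k$ with holomorphic coefficients is \textit{Gevrey} at a point if $|f_k|\le C^{k+1}k!$ near that point. By the Ramis-Sibuya and Borel-Ritt theorems \cite{Balser}, this holds if and only if it is the asymptotic series of holomorphic functions, on finitely many sectors covering a punctured disc, whose differences are exponentially small. If the series is zero, these functions are themselves exponentially small. In particular, the Gevrey property of a formal map does not depend on coordinates.

Fix a nearby smooth fiber $X_b$, take $Z_2(b)=0$, and realize $\hat\Phi$ by a smooth map $\Phi$. Lemma~\ref{dbar} applies with $E=0$ to $\lambda=w^{R}\circ\Phi$ or $w^L\circ\Phi$. Hence, for any chart of $\cX$ at $b$,
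$$(\log\chi_{\gamma_e},\log\chi_{c_2})=\lambda+(k_1(\zeta),k_2(\zeta))+\text{flat}.$$
The $k_i$ are computed by inserting $\lambda$ in (\ref{norm}), adding for $k_1$ the period of a thimble with boundary $c_1$. The function $k_1$ is flat, since it vanishes in the model and $\Phi^*\Omega-\Omega$ is flat. The function $k_2$ has an asymptotic series $\hat k\in\C[[\zeta]]$ which is the same in all directions.

Let $A_{\hat k}$ be the formal automorphism $(x,y)\mapsto(e^{\hat k}x,e^{-\hat k}y)$ of $\cY$. Compose $(\log\chi_{\gamma_e},\log\chi_{c_2})$ with the inverse of $w^R$ or $w^L$. The resulting holomorphic maps are asymptotic to $A_{\hat k}\hat\Phi$ and have exponentially small differences. So $A_{\hat k}\hat\Phi$ is Gevrey along $X_b$, and hence along nearby fibers. This property depends only on the class of $\hat k$ modulo Gevrey series, and it determines that class. The class is therefore constant on the punctured disc. After replacing $\hat\Phi$ by $A_{\hat k}\hat\Phi$, we may assume that $\hat\Phi$ is Gevrey off the nodal fiber.

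Every point of $\{xy=0\}$ is the center of a small polydisc whose distinguished boundary misses $\{xy=0\}$. The coefficients of $\hat\Phi$ are holomorphic on this polydisc. By the maximum principle, $\hat\Phi$ is Gevrey along the nodal fiber as well.

Cover the nodal fiber by finitely many polydiscs, choose holomorphic representatives of $\hat\Phi$ over sectors $S_j$, and patch them with a partition of unity on $X$. We obtain $c>0$ and smooth maps $\Phi_j$ such that
$$\bar\partial\Phi_j,\qquad\Phi_j^*\varpi-\varpi,\qquad\Phi_j-\Phi_{j+1}$$
are $O(e^{-c/|\zeta|})$, with all derivatives, on a fixed neighborhood of the nodal fiber. At any smooth fiber in this neighborhood, Lemma~\ref{dbar} corrects $w^{R}\circ\Phi_j$ and $w^{L}\circ\Phi_j$ to Darboux charts, by terms $O(e^{-c/(3|\zeta|)})$. Up to $O(e^{-c/(4|\zeta|)})$, the constants $k_1$ of these charts vanish as before. To the same accuracy their constants $k_2$ agree on adjacent sectors, because the jumps (\ref{OV}) are Hamiltonian. So the normalized charts have the jumps (\ref{OV}) to every order less than $c/4$. Together with (W3), this proves the proposition.
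\end{proof}

To pass from one fiber to another we use Borel transforms. Let $f=(f_l)$ be finitely many exponentially small holomorphic functions of $\zeta$, each defined near a ray $l$. Set
$$Lf(u)=\sum_l\int_lf_l(\zeta)\,e^{u/\zeta}\,\frac{d\zeta}\zeta,$$
integrating outwards from $0$ to a small radius. Changing the radius adds an entire function. If the $f_l$ have order greater than $E$, then $Lf$ is holomorphic near the disc $|u|\le E$. A \textit{piecewise holomorphic} function is a collection $G$ of holomorphic functions near the closed sectors cut out by finitely many rays. Its jumps are $G^+-G^-$.

\begin{lem}\label{borel}
Let $E\ge E_1\ge0$.
\begin{enumerate}
\item[(1)] If $G$ is flat and its jumps $f$ have order greater than $E$, then $Lf$ is entire and $G$ has order greater than $E$.
\item[(2)] If $f$ has order greater than $E_1$ and $Lf$ extends holomorphically near $|u|\le E$, then there is $G$ of order greater than $E_1$ whose jumps are $\equiv_Ef$. Here $G$ may have additional rays, on which we put $f_l=0$.
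\end{enumerate}
\end{lem}
\begin{proof}
(1) By Cauchy's theorem, $(Lf)^{(k)}(0)=-\oint_{|\zeta|=r_0}G\zeta^{-k-1}d\zeta=O(r_0^{-k})$, so $Lf$ is entire. Now apply Cauchy's formula to $G\zeta^{-k}$, turning a ray slightly if $\zeta$ is close to it. For some $E'>E$ and all $k$ we get
$$|G(\zeta)|\le C|\zeta|^k\big(k!\,E'^{-k}+r_0^{-k}\big).$$
Multiplying by $(E''/|\zeta|)^k/k!$ and summing shows that $Ge^{E''/|\zeta|}$ is bounded for $E''<E'$.

(2) The Cauchy integral $G_1=\frac1{2\pi i}\sum_l\int_lf_l(\zeta')(\zeta'-\zeta)^{-1}d\zeta'$ has jumps $f$ and asymptotic series $\frac1{2\pi i}\sum_k(Lf)^{(k)}(0)\zeta^k$. Choose closely spaced points $u_j$ on a circle of radius slightly greater than $E$. On a thin sector around $u_j$ put
$$G_2=\frac1{2\pi i\zeta}\int_0^{u_j}Lf(u)\,e^{-u/\zeta}du.$$
Then $G_2$ has the same asymptotic series. Its jumps are integrals over short arcs of the circle, so they have order greater than $E$. Apply (1) to $G=G_1-G_2$, with $E_1$ in place of $E$.
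\end{proof}

\begin{lem}\label{linear}
Let $0<4\delta<E_0$. Let $w$ be a system of charts at $b_0$ with jumps $(K_l)$ to order $E_0-\delta$, where each $K_l$ is the flow of a Hamiltonian of order greater than $3\delta$. Then
\begin{equation}\label{error}
w^+-K_l(w^-)\equiv_{E_0+\delta}\sum_nH_{l,n}(\zeta)\,e^{n\cdot w}\,(n_2,-n_1),
\end{equation}
where $n$ runs over a finite subset of $\Z^2\setminus\{0\}$ and $H_{l,n}$ has order greater than $E_0-\delta$. Put $L_n=L\big((H_{l,n})_l\big)$. For $b$ near $b_0$ and $|E-E_0|\le\delta$, the following are equivalent.
\begin{enumerate}
\item[(1)] There is a system of charts at $b$ with jumps $(K_l)$ to order $E$.
\item[(2)] Each $L_n$ extends holomorphically near the disc $|u-n\cdot Z(b)|\le E$.
\end{enumerate}
\end{lem}
\begin{proof}
The product of a term of order greater than $E_0-\delta$ with a term of order greater than $3\delta$ is negligible for $\equiv_{E_0+\delta}$. In particular, either chart $w^\pm$ may be used on the right of (\ref{error}).

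Let $\xi$ be the left side of (\ref{error}). It is the difference of two normalized Darboux charts. Condition (b) shows that its divergence is quadratic in its derivatives, and so is negligible. Hence $\xi$ is a function of $\zeta$ plus a Hamiltonian vector field, up to a negligible term. By (\ref{norm}) the function of $\zeta$ is negligible too. By (\ref{laurent}), so is the sum of all but finitely many Laurent terms. This proves (\ref{error}).

Take $b$ so close to $b_0$ that all these estimates hold at $b$. Put $f_{l,n}=H_{l,n}e^{n\cdot Z(b)/\zeta}$. These functions have order greater than $E_0-\delta$, and
$$L\big((f_{l,n})_l\big)(u)=L_n(u+n\cdot Z(b)).$$

Assume (2). Lemma~\ref{borel}(2) gives functions $G_n$ of order greater than $E_0-\delta$ with jumps $\equiv_Ef_{l,n}$. Apply to the charts the time-one flow of $-\sum_nG_n\,e^{n\cdot(w-Z(b)/\zeta)}$. This cancels the right side of (\ref{error}) to order $E$, and all other changes are negligible. So (1) holds.

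Assume (1), and let $w'$ be such a system. On a common subdivision into sectors, $\eta=w'-w$ is exponentially small, and
$$\eta^+-\eta^-\equiv_E-\xi+\big(K_l(w^-+\eta^-)-K_l(w^-)-\eta^-\big).$$
If $\eta$ has order greater than $e$, its jumps thus have order greater than $\min(e+3\delta,E_0-\delta)$. By Lemma~\ref{borel}(1), applied uniformly on the sections $\{p\}\times D$, so does $\eta$. After finitely many steps, $\eta$ has order greater than $E_0-\delta$, and hence $\eta^+-\eta^-\equiv_E-\xi$.

Take the coefficient of $e^{n\cdot w}$ in $\eta$ and multiply it by $e^{n\cdot Z(b)/\zeta}$. The result is flat and piecewise holomorphic, with jumps $\equiv_E-f_{l,n}(n_2,-n_1)$. By Lemma~\ref{borel}(1) the transform of these jumps is entire. This gives (2).
\end{proof}

\begin{prop}\label{barrier}
Suppose that $\cE(b_0)<\infty$, and take $Z(b_0)=0$. Then there are $n\in\Z^2\setminus\{0\}$ and $u_0\in\C$ with $|u_0|=\cE(b_0)$ such that
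$$\cE(b)\le|u_0-n\cdot Z(b)|\quad\text{for $b$ near $b_0$}.$$
Consequently, $\log\cE$ is superharmonic on $B'$ or identically $+\infty$.
\end{prop}
\begin{proof}
Put $E_0=\cE(b_0)$, and let $K_l$ be the flows at $b_0$ truncated at mass $E_0+1$. For small $\delta$, apply Lemma~\ref{linear} to a system of order $E_0-\delta$. By Lemma~\ref{move}, condition (1) says that $N$ is realized to order $E$ at $b$.

Taking $b=b_0$, we see that the least radius of convergence of the $L_n$ at $0$ is exactly $E_0$. So some $L_n$ is holomorphic for $|u|<E_0$ and has a singular point $u_0$ on the boundary circle. For $b$ near $b_0$, condition (2) then fails for $E=|u_0-n\cdot Z(b)|$. This proves the inequality. The function $\log|u_0-n\cdot Z|$ is harmonic near $b_0$, so the lower semicontinuous function $\log\cE$ satisfies the local super-mean-value inequality.
\end{proof}

Suppose now that all singular fibers are nodal. Give $B$ the metric
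$$ds=\min_{\mu\neq0}|dZ_\mu|,$$
where $\mu$ runs over $H_1(X_b,\Z)$. It is continuous and positive, and equals $|dZ_{\gamma_e}|$ near a nodal fiber. Let $d(b)$ be the distance from $b$ to the boundary, that is, the supremum of the radii of compact closed balls about $b$. If $B$ is compact or complete, then $d(b)=\infty$. We can now prove our first main result.

\begin{thm}\label{main}
Let $X\to B$ be an elliptic fibration whose singular fibers are nodal, and let $N$ be a wall-crossing structure with Ooguri-Vafa initial data. Then the twistor space of every hyperk\"ahler metric on $X$ with holomorphic form $\omega_+$, and more generally every admissible family, realizes $N$ at each $b\in B'$ to every order $E<d(b)$.
\end{thm}
\begin{proof}
Suppose that $\cE(b)<R<d(b)$. By Propositions~\ref{node} and~\ref{barrier}, $\log\cE$ is superharmonic on $B'$ and bounded below near each puncture. So it extends to a superharmonic function on $B$.

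Let $Q$ be the compact ball of radius $R$ about $b$. It contains finitely many singular values. Composing the distance from $b$ with a suitable piecewise linear function, we find a function $\phi\ge0$ on $Q$ with Lipschitz constant less than $1$, such that $\phi(b)=0$, $\phi>\cE(b)$ at distance $R$, and $\phi$ is constant near each singular value. The lower semicontinuous function $\cE+\phi$ attains its minimum on $Q$ at a point $b_0$ of the open ball.

If $b_0$ is a singular value, then $\cE$ has a local minimum there. By the minimum principle it is constant nearby. So we may assume that $b_0\in B'$. Take $n$ and $u_0$ from Proposition~\ref{barrier}, and move away from $b_0$ so that $n\cdot Z$ travels straight towards $u_0$. Since $|d(n\cdot Z)|\ge ds$, the function $\cE$ drops by at least the distance traveled, while $\phi$ rises by less. This contradicts minimality.
\end{proof}

For the fibration of \cite{Chan}, the base is a disc with coordinate $a=Z_{\gamma_e}$, and the disc corrections are $N(k\gamma_e;b)=(-1)^{k-1}/k^2$ for all $b$ and all $k\neq0$. So the theorem says that \textit{the formulas (\ref{OV}) are the jumps of every hyperk\"ahler metric on this fibration, to every order less than $d(b)$}.

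The charts in Theorem~\ref{main} involve choices, but their jumps do not.

\begin{prop}\label{unique}
Take $Z(b)=0$. For finitely many rays $l$, let $H_l$ and $H_l'$ be finite sums of terms $c(\zeta)e^{z/\zeta}e^{n\cdot w}$, where $c$ is holomorphic at $0$, $n\neq0$, $0<|z|\le E$ and $z/\zeta<0$ on $l$. If the flows of both $(H_l)$ and $(H_l')$ occur as jumps to order $E$ at $b$, then $H_l=H_l'$ for all $l$.
\end{prop}
\begin{proof}
Collect terms with the same $(n,z)$. Suppose that the differences $H_l'-H_l$ are not all zero, and let $E_0$ be the least $|z|$ occurring in them. Apply Lemma~\ref{linear}, with small $\delta$, to the system for $(H'_l)$ and the flows of $(H_l)$. The right side of (\ref{error}) can be taken to be the Hamiltonian field of the terms of $H_l'-H_l$ with $|z|=E_0$.

Such a term contributes $\int_lc(\zeta)e^{(z+u)/\zeta}d\zeta/\zeta$ to $L_n$. This function is holomorphic at every point of $|u|\le E_0$ other than $-z$. If $c$ vanishes to order $k$ at $0$, its $k$-th derivative is unbounded as $u\to-z$ radially. Different terms have different singular points, so some $L_n$ does not extend near $|u|\le E_0$. Thus the flows of $(H_l)$ do not occur to order $E_0\le E$, a contradiction.
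\end{proof}

\begin{prop}\label{sharp}
Restrict the fibration of \cite{Chan} to a small disc $|a|<r_0$. For every $b\in B'$ and every $E>d(b)$, there is a hyperk\"ahler metric with the same central charges which does not realize (\ref{OV}) to order $E$ at $b$.
\end{prop}
\begin{proof}
For small $r_0$ we have $d(b)=r_0-|a(b)|$, and the Gibbons-Hawking potential $V$ of the Ooguri-Vafa metric has a positive lower bound. Choose $a_1$ with $|a_1|>r_0$ and $|a(b)-a_1|<E$.

Consider the identity $\Omega=d\log\chi_e\wedge d\log\chi_m$ of \cite{GMN}, recalled in \cite[Section~2]{Chan}. It is linear in $V$, the connection form and $\log\chi_m$. The form $d\log\chi_e$ is invariant under translations of $a$ and of the periodic coordinate $\theta_e$. So the identity holds for each Fourier mode in $\theta_e$, and for its translates.

Add to these data $\varepsilon$ times their modes $\pm1$, translated by $a_1$. For small real $\varepsilon\ne0$ the potential stays positive, so we obtain a hyperk\"ahler metric. The central charges depend only on the zero modes and are unchanged. The new coordinates have the jumps (\ref{OV}) and two more, generated by nonzero multiples of $(e^{-a_1/\zeta-\zeta\bar a_1}\chi_e)^{\pm1}$. These have $|z|=|a(b)-a_1|<E$, and Proposition~\ref{unique} applies.
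\end{proof}

\section{Holomorphic discs and Ricci-flat metrics on K3 surfaces}\label{secK3}

Let $X\to\mathbb P^1$ be an elliptic K3 surface. Call $b\in B'$ \textit{generic} if $Z_\gamma(b)$ and $Z_{\gamma'}(b)$ are linearly independent over $\mathbb R$ whenever $\langle\gamma,\gamma'\rangle\ne0$. This excludes a countable union of real analytic curves. For generic $b$, Lin defines open Gromov-Witten invariants $\tilde\Omega(\gamma;b)=\tilde\Omega(-\gamma;b)$, which count holomorphic discs with boundary on $X_b$. The wall-crossing transformations of Lagrangian Floer theory are
$$z^{\nu}\mapsto z^{\nu}f_\gamma^{\langle\nu,\gamma\rangle},\qquad
\log f_\gamma=\sum_{k\ge1}k\,\tilde\Omega(k\gamma;b)\,z^{k\gamma},$$
where $z^\gamma$ is the weight of the class $\gamma$; see \cite[Section~2]{Lin20}. These are the flows of (\ref{ham}) with $N=\tilde\Omega$. We use the following results of his, numbered as in the arXiv versions.
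\begin{enumerate}
\item[(L1)] If all singular fibers are nodal, then $\tilde\Omega$ equals the weighted count of tropical discs and satisfies the Kontsevich-Soibelman formula (\cite{Lin21}; see also \cite[Theorem~3.22]{Lin17} and \cite[Theorem~3.5]{Lin20}). A leaf of weight $k$ contributes $(-1)^{k-1}/k^2$. A trivalent vertex contributes the absolute intersection number of its two incoming classes.
\item[(L2)] Every elliptic K3 surface deforms to one whose singular fibers are nodal \cite[Theorem~4.1]{Lin20}.
\item[(L3)] For fixed $\gamma$ and generic $b$, the number $\tilde\Omega(\gamma;b)$ is unchanged by small deformations of the elliptic K3 surface \cite[Theorem~4.3]{Lin20}.
\end{enumerate}

\begin{lem}\label{lin}
If $X$ has only nodal singular fibers and $\operatorname{Pic}X=\Z F$, then $\tilde\Omega$ extends to a wall-crossing structure with Ooguri-Vafa initial data.
\end{lem}
\begin{proof}
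Property (W1) follows from Gromov compactness and the lower bound for the area of discs bounded by fibers near a smooth one. The assumption on $\operatorname{Pic}X$ implies that $\gamma$ is determined by the function $Z_\gamma$, so the formula in (L1) holds class by class. At a non-generic point we define $N$ by the product in (W2), taken at nearby generic points. By (L1) this is well defined and satisfies (W2). The ordering in (W2) is the tropical one: at second order, it makes $N(\gamma+\gamma')$ increase by $|\langle\gamma,\gamma'\rangle|N(\gamma)N(\gamma')$ along the outgoing edge.

The mass of a tropical disc is at least its total length for $ds$. So a disc of small mass ending near a singular value stays near that value. All its edges then carry multiples of the vanishing cycle, and only discs with a single edge have nonzero weight. This gives (W3).
\end{proof}

Other singular fibers are reached by analyticity in the moduli of $X$.

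\begin{thm}\label{K3}
Let $X$ be any elliptic K3 surface, with any Ricci-flat K\"ahler metric. At every generic $b$, its twistor space realizes the open Gromov-Witten invariants $\tilde\Omega(\gamma;b)$ to every order.
\end{thm}
\begin{proof}
By the local Torelli theorem, the deformations of $(X,\omega_+)$ are parametrized by a neighborhood of $[\omega_+]$ in the null quadric of $H^2(X,\C)$. Choose coordinates $(v,\zeta)$ there such that the period on $F$ is $2\pi i\zeta$. The twistor family is a curve $v=v(\zeta)$. Over $\{\zeta=0\}$ the elliptic pencil deforms. By (L2), the members which have a non-nodal singular fiber, or have $\operatorname{Pic}\neq\Z F$, lie in countably many proper analytic subsets.

Consider the family $v=v(\zeta)+tv_1$ for a general vector $v_1$. Trivialize it smoothly so that the sections are holomorphic in $(\zeta,t)$ \cite[Proposition~9.5]{Voisin}. Each slice $\cX_t$ is an admissible family, and $\cX_0$ is the twistor family. For all but countably many small $t$, Lemma~\ref{lin} and Theorem~\ref{main} show that $\cX_t$ realizes its own invariants to every order.

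Near a smooth fiber, the constructions of Section~\ref{sec2} can be made holomorphic in $t$, with uniform estimates. The model (\ref{Tsm}) depends holomorphically on $t$. In Proposition~\ref{formal}, replace $U$ by its product with a $t$-disc, which is still Stein, and constants by functions of $t$. In Lemma~\ref{dbar}, replace $r$ by $r+|t|^2$ and restrict to a $t$-disc. We normalize with loops $c_i$ that do not depend on $t$. As $\oint Z_1\,dZ_2=0$, formula (\ref{norm}) adds terms $k_i(t)/\zeta+O(1)$, with $k_i$ holomorphic and $k_i(0)=0$. We absorb $k_i$ in $Z_i$.

Fix a generic $b$. Consider systems of charts at $b$ which are holomorphic in $t$ near $0$, and whose jumps are given by the numbers $\tilde\Omega(\gamma;b)$ of $X$, uniformly in $t$. Let $E_0$ be the supremum of their orders. By the previous paragraph, $E_0>0$. Suppose that $E_0<\infty$. Let $K_l$ be the flows truncated at mass $E_0+1$, and apply Lemma~\ref{linear} to such a system of order $E_0-\delta$. The resulting functions $L_n(u,t)$ are holomorphic for $|u|<E_0-\delta$ and small $t$.

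By Gromov compactness and (L3), the invariants of $\cX_t$ at $b$ in this range of masses are independent of small $t$. Since $b$ is generic, classes with a common ray at $t=0$ have commuting flows. Moving jumps as in Lemma~\ref{move}, we see that for all but countably many small $t$, the family $\cX_t$ has a system with jumps $(K_l)$ to order $E_0+\delta$. For these $t$, Lemma~\ref{linear} shows that $L_n(\cdot,t)$ extends to $|u|<E_0+\delta/2$.

Write $L_n=\sum_k\alpha_k(t)u^k$. The subharmonic functions $k^{-1}\log|\alpha_k|$ are locally uniformly bounded above. Their upper limit is at most $-\log(E_0+\delta/2)$ almost everywhere, and hence everywhere, by Fatou's lemma and the mean value inequality. By Hartogs' lemma, $L_n$ is holomorphic in $(u,t)$ for $|u|<E_0+\delta/2$ and all small $t$.

The construction in Lemma~\ref{borel}(2) is given by integrals, so it is holomorphic and uniform in $t$. The proof of Lemma~\ref{linear} therefore produces a system, holomorphic in $t$, of order $E_0+\delta/4$. This contradicts the choice of $E_0$. So $E_0=\infty$, and we set $t=0$.
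\end{proof}

We close with two comments on the scope of these results.

\begin{nb}
In \cite{Chan} there are no walls of the first kind, and it is asked how the wall-crossing of \cite{GMN} across such walls is related to disc corrections. On a K3 surface these walls do occur. Theorem~\ref{K3} and Proposition~\ref{unique} show that the sums $\sum\tilde\Omega(\gamma;b)\chi_\gamma$, taken over classes with given boundary and central charge, are determined by the hyperk\"ahler structure in an arbitrarily small neighborhood of $X_b$. So the jumps of the Ricci-flat metric change across these walls exactly as the disc counts do.
\end{nb}

\begin{nb}
Our statements are made one exponential order at a time, as $\zeta\to0$. We do not prove that the infinite products of wall-crossing transformations converge, or that the integral equation of \cite{GMN} reconstructs the metric. Over an incomplete base such a reconstruction is impossible in general, by Proposition~\ref{sharp}. Singular fibers other than nodal ones are treated only on K3 surfaces.
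\end{nb}

\end{document}
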